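\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,slashed}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cB}{\mathcal B}\newcommand{\cS}{\mathcal S}
\newcommand{\bE}{\mathbf E}\newcommand{\bB}{\mathbf B}\newcommand{\bF}{\mathbf F}\newcommand{\bJ}{\mathbf J}
\newcommand{\sH}{\mathsf H}\newcommand{\sd}{\mathsf d}\newcommand{\se}{\mathsf e}\newcommand{\sfb}{\mathsf b}
\DeclareMathOperator{\curl}{curl}\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

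\begin{document}

\title[Derivation of the Euler-Heisenberg equations]{Derivation of the nonlinear Maxwell equations of Euler and Heisenberg}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
According to Euler and Heisenberg, light propagates in the quantum vacuum as in a nonlinear birefringent medium. We derive their time-dependent nonlinear Maxwell equations, in three dimensions and without symmetry assumptions, from the coupled dynamics of the Dirac sea and of a classical electromagnetic field. The model is regularized on a lattice.

The fields vary on a scale $1/\eps$. The magnetic field may be of order one, and the electric field of order $\eps^\theta$ with $\theta>0$ arbitrarily small. The approximation holds up to the times at which the nonlinear terms act at leading order. We also prove that, after charge renormalization, the effective Lagrangian converges to that of Euler and Heisenberg when the lattice is removed, to all orders in the electric field and non-perturbatively in the magnetic field.
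\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Virtual electron-positron pairs make the vacuum respond to an electromagnetic field like a nonlinear dielectric. Heisenberg and Euler~\cite{HE} described this response by adding a local term to Maxwell's Lagrangian. With $\hbar=c=1$ and the charge $e$ absorbed into the fields, their theory consists of the equations
\begin{equation}\label{eq:EH}
\partial_s\,\partial_E\cL(\bE,\bB)+\curl\partial_B\cL(\bE,\bB)=-\bJ,\qquad \partial_s\bB+\curl\bE=0 .
\end{equation}
Here $s$ is the time, $\bJ$ is an external current, $\cL=(|E|^2-|B|^2)/(8\pi e^2)+\cL^{\rm EH}$, and
\begin{equation}\label{eq:LEH}
\cL^{\rm EH}(E,B)=-\frac1{8\pi^2}\int_0^\infty e^{-um^2}\Big(\Phi(u)-1-\frac{u^2}3(b_1^2+b_2^2)\Big)\frac{du}{u^3},
\end{equation}
where $m$ is the electron mass and
$$\Phi(u)=u^2b_1b_2\coth(ub_1)\coth(ub_2),\quad b_1^2+b_2^2=|B|^2-|E|^2,\quad b_1^2b_2^2=-(E\cdot B)^2 .$$
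For $E\ne0$ the integrand may have poles, which reflect pair creation~\cite{Sw}. Its Taylor expansion in $E$ can always be integrated term by term, and we call $\cL^{\rm EH}_n(E,B)$ the resulting term of degree $n$. For weak fields,
$$\cL^{\rm EH}\approx\frac{(|E|^2-|B|^2)^2+7(E\cdot B)^2}{360\pi^2m^4}.$$

The best known predictions of the theory are statements about \emph{solutions} of~\eqref{eq:EH}: birefringence and photon splitting in a strong magnetic field~\cite{Ad}, the scattering of light by light, and the steepening of waves near magnetars~\cite{HH}. The usual argument computes~\eqref{eq:LEH} for a prescribed constant field, and then postulates that a dynamical field obeys the corresponding Euler-Lagrange equations.

The first rigorous derivation is due to Gravejat, Lewin and S\'er\'e~\cite{GLS}. They showed that the Pauli-Villars-regulated vacuum energy, constructed in~\cite{GHLS}, converges to the regularized version of $-\int\cL^{\rm EH}(0,B)$ for a slowly varying magnetic field. Morellini~\cite{Mo} extended this to positive temperature; see also~\cite{BM} for the free energy with an electrostatic potential and~\cite{LL} for a scalar field. In these works the field is static and prescribed. Static self-consistent fields were constructed in~\cite{GHLS} for weak sources, and a time-dependent model with Coulomb interaction only was solved in~\cite{HLS}. For crystals, the macroscopic linear dielectric response has been derived in Hartree models~\cite{CL,CS}, and linear Maxwell equations have been obtained by asymptotic expansions in~\cite{ELY}. We know of no published derivation of the dynamics~\eqref{eq:EH}.

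Our purpose is to give one. We let the Dirac sea and the classical field evolve together, starting from the ground state, and we apply a slowly varying external current. We prove that the field follows the solution of~\eqref{eq:EH}. The electric potential differences are much larger than $2m$ in our regime, so the sea is not close to the ground state of the electromagnetic Dirac operator. Moreover, the short waves of the field are in resonance with real pairs, and we have to show that they are not amplified over very long times.

Our argument needs a regularization that preserves both gauge invariance and the positivity of the energy. We therefore use Wilson's lattice~\cite{Wi} instead of the Pauli-Villars fields. The resulting equations are those used in real-time simulations of strong-field QED~\cite{AS,KHB}. As in~\cite{GLS}, the electromagnetic field is not quantized, the limit of slow variation is taken at fixed cut-off, and the cut-off is removed afterwards in the effective Lagrangian.

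\section{Main results}

\subsection{The lattice-regulated Dirac vacuum}
The lattice spacing is our unit of length, so that the continuum limit is $m\to0$. We work on $\Z^3$ or on the torus $(\Z/L\Z)^3$. A potential $A$ assigns a real number $A_l=A_j(x)$ to each link $l=(x,x+e_j)$, and $\curl$ and $\dv$ are defined with forward differences. On $\C^4$-valued functions we set $T_j\psi(x)=e^{-iA_j(x)}\psi(x+e_j)$ and
$$H_A=\sum_{j=1}^3\alpha_j\frac{T_j-T_j^*}{2i}+\beta(m+W),\qquad W=\sum_{j=1}^3\Big(1-\frac{T_j+T_j^*}2\Big)\ge0,$$
with the usual Dirac matrices. Since $\Re(\beta H_A)=m+W$, we have $|H_A|\ge m$ for every $A$. The static vacuum is the projection $P_A=\mathbf 1(H_A<0)$, with energy $\cF(A)=-\frac12\tr|H_A|$.

In the temporal gauge, the one-body density matrix $\gamma$ and the potential solve
\begin{equation}\label{eq:MD}
\boxed{\begin{aligned}&i\dot\gamma=[H_A,\gamma],\qquad j_l=-\tr(\partial_lH_A\,\gamma),\\
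&\kappa_E\ddot A+\kappa_B\curl^*B=j+j_{\rm ext},\end{aligned}}
\end{equation}
where $\partial_l=\partial/\partial A_l$ and $E=-\dot A$. The constants $\kappa_E,\kappa_B>0$ play the role of $1/(4\pi e^2)$. We allow them to differ because the lattice renormalizes the speed of light.

We solve~\eqref{eq:MD} on the torus, starting from the ground state in a constant field $B_0\in2\pi L^{-2}\Z^3$, which may be zero. That is, we fix $A_0$ with $\curl A_0=B_0$ modulo $2\pi$ and take
\begin{equation}\label{eq:init}
A(0)=A_0,\quad\dot A(0)=0,\quad\gamma(0)=P_{A_0},\qquad B:=B_0+\curl(A-A_0).
\end{equation}
The solution is unique and global, since $\gamma$ remains a projection and $j$ is bounded.

We next define the effective Lagrangian. For a smooth path $H(t)=H_{A(t)}$, let
\begin{equation}\label{eq:Pn}
P_n(t)=\frac1{2\pi i}\oint_\Gamma(-iR\,\partial_t)^nR\;dz,\qquad R=(z-H(t))^{-1},
\end{equation}
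where $\Gamma$ encloses the negative spectrum and each $\partial_t$ acts on everything to its right. For constant vectors $E,B$ we take $A(t)=B\times x/2-tE$ on $\Z^3$ and put
\begin{equation}\label{eq:Ln}
\cL_n(E,B)=\int_m^\infty\Big(\tr_{\C^4}\beta P_n(0,0)+2\delta_{n0}\Big)\,dm',
\end{equation}
where $P_n$ is computed with the mass $m'$. By Lemma~\ref{lem:action} below, $\cL_n$ is smooth in $B$, is a homogeneous polynomial of degree $n$ in $E$, and is even in $(E,B)$. We fix any smooth even function $\cL_{\rm vac}$ with Taylor series $\sum_n\cL_n$ at $E=0$, and we set
\begin{equation}\label{eq:L}
\cL(E,B)=\frac{\kappa_E}2|E|^2-\frac{\kappa_B}2|B|^2+\cL_{\rm vac}(E,B).
\end{equation}

Finally, we call a compact set $\cB\subset\R^3$ \emph{stable} if there is $c>0$ such that
\begin{equation}\label{eq:stable}
\kappa_B\|\curl a\|^2+\langle a,\cF''(B\times x/2)a\rangle\ge c\|\curl a\|^2
\end{equation}
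for all $B\in\cB$ and all finitely supported $a$ on $\Z^3$. This says that these constant fields are linearly stable for the static energy. Theorem~\ref{thm:cont} gives a sufficient condition.

\subsection{Derivation of the Euler-Heisenberg equations}
We write $\eps=1/L$ and $\mathbb T^3=(\R/\Z)^3$. Bold letters denote macroscopic fields, and $C^k$ norms refer to both space and time.

\begin{theorem}[Derivation of the Euler-Heisenberg equations]\label{thm:main}
Let $m,\kappa_E,\kappa_B>0$ and let $\cB$ be stable. Fix $0<\theta<1/2$, $s_*>0$ and constants $(C_k)_{k\ge0}$, and set $\delta=\eps^\theta$. Let $\bF=(\bE,\bB)$ be a smooth solution of~\eqref{eq:EH} on $(-\infty,s_*/\rho]\times\mathbb T^3$, for the Lagrangian~\eqref{eq:L}. Assume that $\bF=(0,B_0)$ for $s\le0$, that $\bB$ takes its values in $\cB$, and that one of the following holds:
\begin{itemize}
\item[(a)] $\rho=\delta$, and $\|\bE\|_{C^k}\le C_k\delta$, $\|\bB\|_{C^k}\le C_k$ for all $k$;
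\item[(b)] $\rho=\delta^2$, and $\|\bE\|_{C^k}+\|\bB\|_{C^k}\le C_k\delta$ for all $k$.
\end{itemize}
Then, for $\eps$ small enough, the solution of~\eqref{eq:MD}--\eqref{eq:init} with $j_{\rm ext}(t,x)=\eps\bJ(\eps t,\eps x)$ satisfies
\begin{equation}\label{eq:main}
\sup_x\big|(E,B)(t,x)-\bF(\eps t,\eps x)\big|\le C\,\frac\eps\delta,\qquad\|\gamma(t)-P_{A(t)}\|\le C\delta
\end{equation}
for all $0\le t\le s_*/(\eps\rho)$. The constant $C$ and the threshold for $\eps$ depend only on $\cL$ and on the fixed parameters.
\end{theorem}

The solution $\bF$ may depend on $\eps$. For instance, let $\bJ=\delta\bJ_0$ with $\bJ_0\in C_c^\infty((0,\infty)\times\mathbb T^3)$, and let $B_0$ stay in a compact subset of the interior of $\cB$. The system~\eqref{eq:EH} is symmetric hyperbolic by Lemma~\ref{lem:garding}. The classical theory~\cite{Ma} then provides, for some $s_*>0$, a solution satisfying (a), and one satisfying (b) if $B_0=0$.

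These solutions are waves of amplitude $\delta$, and the error $\eps/\delta$ is $o(\delta)$. The time $1/\delta$ in (a) is the one on which the quadratic terms (photon splitting, steepening) act at leading order. The time $1/\delta^2$ in (b) plays the same role for the cubic terms (scattering of light by light). Case (a) also covers a strong inhomogeneous magnetic field that is slowly built up from the free vacuum.

Since $\theta$ is arbitrarily small, the estimate~\eqref{eq:main} can resolve any given order of the expansion in $E$. We do not expect the result to hold for a general electric field of order one, because real pairs are then created at a rate independent of $\eps$.

\subsection{Charge renormalization \& the Euler-Heisenberg Lagrangian}
By the rotation and inversion symmetries of the lattice, $\cL_n=0$ for odd $n$, and the second order Taylor polynomial of $\cL_{\rm vac}$ at the origin has the form
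$${\rm const}+\frac{z_E}2|E|^2-\frac{z_B}2|B|^2 .$$
Let $\cL_n^{\rm ren}$ be the term of degree $n$ in $E$ that remains after subtracting this polynomial.

\begin{theorem}[Stability and continuum limit]\label{thm:cont}
\emph{(i)} For every $K>0$ there is $C_K$ such that, for $0<m\le1$, the ball $\{|B|\le Km^2\}$ is stable when $\kappa_B>C_K\log(2/m)$. Moreover, $|z_E|+|z_B|\le C\log(2/m)$.

\emph{(ii)} For every $n\ge0$ we have, locally uniformly on $\R^6$ together with all derivatives,
$$\lim_{m\to0}m^{-4}\cL_n^{\rm ren}(m^2E,m^2B)=\cL_n^{\rm EH}(E,B)\big|_{m=1}.$$
\end{theorem}

Given a physical charge $e_{\rm ph}$, we set $\kappa=1/(4\pi e_{\rm ph}^2)$, $\kappa_E=\kappa-z_E$ and $\kappa_B=\kappa-z_B$. Up to a constant, $\cL$ then has the expansion
$$\frac{|E|^2-|B|^2}{8\pi e_{\rm ph}^2}+\sum_{n\ge0}\cL_n^{\rm ren}(E,B).$$
Theorem~\ref{thm:main} applies to magnetic fields up to $K$ times the critical field $m^2$, provided that $e_{\rm ph}^2\log(2/m)$ is smaller than a constant depending on $K$. The cut-off may thus be exponentially large in $1/e_{\rm ph}^2$. The Landau pole imposes a restriction of the same form in~\cite{GLS}.

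In particular we obtain the birefringence of the vacuum. Take $B_0$ along $e_3$ and waves travelling along $e_1$. The linearization of~\eqref{eq:EH} at $(0,B_0)$ gives the two refractive indices
$$n_\parallel^2=\frac{\kappa+\partial_{E_3}^2\cL^{\rm EH}+o(1)}{\kappa-\partial_{B_2}^2\cL^{\rm EH}+o(1)},\qquad
n_\perp^2=\frac{\kappa+\partial_{E_2}^2\cL^{\rm EH}+o(1)}{\kappa-\partial_{B_3}^2\cL^{\rm EH}+o(1)},$$
where $o(1)\to0$ as $m\to0$ with $B_0/m^2$ bounded. For weak fields, the main terms give the familiar values $n_\parallel-1\approx7\zeta$ and $n_\perp-1\approx4\zeta$, with $\zeta=e_{\rm ph}^2|B_0|^2/(90\pi m^4)$.

\subsection{The adiabatic limit}
We now describe the proof informally. In the temporal gauge $\dot H=O(\delta)$, so that $\gamma$ has an adiabatic expansion as long as the field is slowly varying. The corresponding current derives from a local gauge-invariant action. This allows us to solve~\eqref{eq:MD} up to any power of $\eps$.

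The main difficulty is the stability of this approximate solution. A perturbation of the field need not be slow, and it can create pairs which the electric field then accelerates. An energy estimate only gives a growth like $e^{C\delta t}$, which is useless at $t\sim1/(\eps\rho)$.

We use instead a multiplier that measures the energy at low frequencies and the wave action, that is, the number of photons and pairs, at high frequencies. The action is not changed by the acceleration. At low frequencies no pairs are created, and gauge invariance shows that the coefficients vary at the rate $\eps\rho$ instead of $\delta$. Wave action as an adiabatic invariant~\cite{Wh} and multiplier estimates with exponential weights~\cite{Kr} are classical ideas, which we combine here.

\section{Proof of Theorem~\ref{thm:main}}

We write $\|\cdot\|$ for operator norms and Hilbert space norms. Inner products are antilinear in the first variable. Our expansions are truncated at an order $N\ge2$, on which the constants may depend. A quantity is \emph{negligible} if it is $O(\eps^{p(N)})$ with $p(N)\to\infty$ as $N\to\infty$. Note that $\eps\le\delta^2\le\rho\le\delta$.

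\subsubsection*{Step 1: Adiabatic expansion}
The operators~\eqref{eq:Pn} are the terms of Nenciu's expansion~\cite{Ne}, in the form given by Sj\"ostrand~\cite{Sj}. We denote by $P_n'[X]$ the derivative of $P_n$ with respect to the path $H$, in the direction $X(t)$.

\begin{lemma}\label{lem:adiab}
We have $[H,P_0]=0$ and $[H,P_{n+1}]=i\dot P_n$. If $X_1$ is trace-class and compactly supported in time, and $X_2$ is bounded, then
\begin{equation}\label{eq:sym}
\int\tr\big(X_1P_n'[X_2]\big)\,dt=\int\tr\big(X_2P_n'[X_1]\big)\,dt .
\end{equation}
\end{lemma}

\begin{proof}
Consider formal series in $\hbar$ whose coefficients are smooth in $t$ and holomorphic in $z$ near $\Gamma$, with the associative product
$$X\#Y=\sum_{k\ge0}\frac{(i\hbar)^k}{k!}\,\partial_z^kX\,\partial_t^kY .$$
The series $G=\sum_n\hbar^n(-iR\partial_t)^nR$ is a right inverse of $z-H$. Since $z-H$ is invertible at leading order, $G$ is also a left inverse. Integrate $(z-H)\#G=G\#(z-H)$ over $\Gamma$. The $z$-derivatives drop out, and we find $i\hbar\dot P=[H,P]$ for $P=\sum_n\hbar^nP_n$.

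Next, $G'[X]=G\#X\#G$. The functional $\int dt\oint dz\,\tr$ is cyclic for $\#$, by integration by parts in $z$ and $t$. Applying it to $X_1\#G\#X_2\#G$ gives~\eqref{eq:sym}.
\end{proof}

With $\gamma^N=\sum_{n\le N}P_n$, the lemma gives
\begin{equation}\label{eq:gN}
i\dot\gamma^N-[H,\gamma^N]=i\dot P_N .
\end{equation}
If $H$ is constant for $t\le0$ and $\gamma$ is the solution of $i\dot\gamma=[H,\gamma]$ with $\gamma(0)=P_0(0)$, it follows that
\begin{equation}\label{eq:adiab}
\|\gamma(t)-\gamma^N(t)\|\le\int_0^t\|\dot P_N\| .
\end{equation}
Applied to $H(\eta t)$ with $\eta\to0$, this identifies the $P_n$ as the coefficients of an asymptotic expansion of $\gamma$. They are therefore self-adjoint, and they inherit the symmetries of $\gamma$. In particular, the charge conjugation $\mathcal C\psi=i\beta\alpha_2\bar\psi$ satisfies $\mathcal CH_A\mathcal C^{-1}=-H_{-A}$ and $\mathcal C\beta\mathcal C^{-1}=-\beta$. It maps $P_n[A]$ to $\delta_{n0}-P_n[-A]$, so that $\tr_{\C^4}\beta P_n(0,0)$ is even in $A$.

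\subsubsection*{Step 2: The effective action}
On the space $\mathfrak S_2$ of Hilbert-Schmidt operators we define
$$\sH X=[H_A,X],\qquad S_0X=[X,P_A].$$
These are commuting self-adjoint operators, and $S_0^2$ is the projection on the off-diagonal blocks. On its range, $S_0\sH=|\sH|\ge2m$. We also set $Va=\sum_la_l\,\partial_lH_A$, which is uniformly bounded from $\ell^2$ to $\mathfrak S_2$.

Computing residues, we find $P_0'[X]=-|\sH|^{-1}S_0^2X$. The term of $P_2$ containing $\ddot H$ is
\begin{equation}\label{eq:P2}
-\frac1{2\pi i}\oint R^3\ddot HR\,dz=|\sH|^{-3}S_0^2\ddot H .
\end{equation}
The first formula gives
\begin{equation}\label{eq:Fpp}
\cF''(A)=\diag\big(\tr\,\partial_l^2H_A\,P_A\big)-V^*|\sH|^{-1}S_0^2V .
\end{equation}

Let $Y=(B,E,\dot E,\dots)$ be a finite family of bounded fields on $\Z^3$. We call a function of $Y$ \emph{quasi-local} if it equals $\sum_{r\ge0}\Psi_r(Y)$, where $\Psi_r$ is a smooth function of the values of $Y$ in $[-r,r]^3$ whose partial derivatives of any fixed order are $O(e^{-cr})$ on bounded subsets of $\ell^\infty$. We give $E^{(k)}$ the weight $k+1$.

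\begin{lemma}[Local action]\label{lem:action}
There are even quasi-local functions $\ell_n(Y)$, polynomial of weight $n$ in $E,\dot E,\dots$ and equal to $\cL_n$ on constant fields, with the following properties.

\emph{(i)} On $\Z^3$, the current $j_{n,l}=-\tr(\partial_lH\,P_n)$ is the variational derivative with respect to $A_l$ of $\int\sum_x\ell_n(Y(x+\cdot))\,dt$.

\emph{(ii)} The function $\ell_2$ depends only on $(B,E)$, and the Hessian $\chi(B)$ of $\sum_x\ell_2$ with respect to $E$ is non-negative.

On the torus, with $Y$ extended periodically, \emph{(ii)} remains true, and \emph{(i)} holds up to an error which is $O(e^{-cL})$ together with its derivatives with respect to the fields.
\end{lemma}

\begin{proof}
For $z\in\Gamma$ we have $c\le|z-H|^2\le C$, and hence
$$R=C^{-1}(\bar z-H)\sum_{k\ge0}\big(1-C^{-1}|z-H|^2\big)^k .$$
The $k$th term is a polynomial in $H$. Its derivatives of any fixed order with respect to $A$ are $O(e^{-ck})$, uniformly in $A$. Insert this series in~\eqref{eq:Pn} and collect the terms of total degree $r$ in $H$. Their $(0,0)$ entry involves only the links of $[-r,r]^3$, and it is invariant under time-independent gauge transformations.

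At a given time we may thus replace $A$ by the axial gauge potential centered at $0$. In each cube, this potential is a linear function of the values of $B$ in that cube, with coefficients $0,\pm1$, and it is defined even when $\dv B\ne0$. Hence $\tr_{\C^4}\beta P_n(0,0)$ is quasi-local, even and of weight $n$. The same expansion applies to $j_n$. It coincides with the expansion on the torus for $r<L/4$, which gives the error $O(e^{-cL})$.

Define $\ell_n$ by the integral~\eqref{eq:Ln}, now for general $Y$. For large $m'$, write $H=m'(\beta+H^0/m')$ and expand in powers of $H^0/m'$. For $n\ge1$ we get $P_n=O(m'^{-n-1})$. For $n=0$ the leading term is $(1-\beta)/2$, and the next one is off-diagonal with respect to $\beta$. The integrand is therefore $O(m'^{-2})$, with the same locality, and $\ell_n$ is quasi-local.

For a compactly supported variation $a$, \eqref{eq:sym} shows that the variation of the action is
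$$\int_m^\infty dm'\int\tr\big(\beta P_n'[Va]\big)\,dt=\int_m^\infty dm'\int\tr\big(Va\,\partial_{m'}P_n\big)\,dt=\int\langle a,j_n\rangle\,dt .$$
There is no contribution from $m'=\infty$, because $Va$ vanishes on the diagonal. This proves (i).

The function $\ell_2$ is the sum of a quadratic form in $E$ and of a term $y(B)\cdot\dot E$. We subtract $\frac d{dt}(y(B)\cdot E)$, in which we substitute $\dot B=-\curl E$. This removes $\dot E$, and it changes neither (i), nor the parity, nor the value on constant fields. The coefficient of $\ddot A$ in $j_2$ is then $-\chi(B)$. By~\eqref{eq:P2}, $\chi=V^*|\sH|^{-3}S_0^2V\ge0$. For periodic $B$, the Hessian on the torus is a Bloch fiber of this operator.
\end{proof}

On the torus we introduce the truncated action
$$\cS^N=\int\Big(\frac{\kappa_E}2\|E\|^2-\frac{\kappa_B}2\|B\|^2+\sum_x\sum_{n\le N}\ell_n(Y(x+\cdot))\Big)\,dt .$$
We also write $K_B=\kappa_B-\partial_B^2\sum_x\ell_0$. By Lemma~\ref{lem:action} with $n=0$,
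\begin{equation}\label{eq:KB}
\kappa_B\curl^*\curl+\cF''(A)=\curl^*K_B\curl ,
\end{equation}
exactly on $\Z^3$ and up to $O(e^{-cL})$ on the torus. All the Hessians of $\sum_x\ell_n$ have exponentially decaying entries, so they are bounded on $\ell^2$ uniformly in $L$.

\subsubsection*{Step 3: Coercivity}

\begin{lemma}\label{lem:garding}
For $B\in\cB$ we have $\kappa_B-\partial_B^2\cL_0\ge c$ and $\partial_E^2\cL_2\ge0$. Let now $B(x)$ be a field on the torus which stays within $O(\delta)$ of $\cB$, with discrete gradient $O(\eps)$. Then, for $\eps$ small,
$$\langle\sfb,K_B\sfb\rangle\ge c\|\sfb\|^2\qquad\text{whenever }\dv\sfb=0 .$$
\end{lemma}

\begin{proof}
For constant $B$, the operator $K_B$ is a convolution with a continuous symbol $\widehat K(B,k)$. By~\eqref{eq:stable} and~\eqref{eq:KB}, $\widehat K\ge c$ on the range of $\widehat\curl(k)$, which for $k\neq0$ is the kernel of $\widehat\dv(k)$. Every real vector is a limit of such vectors as $k\to0$ in an orthogonal direction. Hence the real symmetric matrix $\widehat K(B,0)=\kappa_B-\partial_B^2\cL_0$ is at least $c$. Similarly, $\partial_E^2\cL_2$ is the symbol of $\chi$ at $k=0$.

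By compactness, there is $C$ such that $\widehat K+C\,\widehat\dv{}^*\widehat\dv\ge c/2$ for all $k$ and all $B\in\cB$. For variable $B$, localize $K_B+C\dv^*\dv$ with a quadratic partition of unity at the scale $\sqrt L$, and freeze $B$ in each piece. The entries decay exponentially, so the error is $O(\sqrt\eps+\delta)\|\sfb\|^2$.
\end{proof}

\subsubsection*{Step 4: An approximate solution}
Let $j[A]$ be the current of the solution $\gamma$ of $i\dot\gamma=[H_A,\gamma]$ with $\gamma(0)=P_{A_0}$. The system~\eqref{eq:MD} reads
$$\cE[A]:=\kappa_E\ddot A+\kappa_B\curl^*B-j[A]=j_{\rm ext}.$$
We say that a smooth field $\bF$ is \emph{admissible} if it satisfies $\partial_s\bB+\curl\bE=0$, equals $(0,B_0)$ for $s\le0$, obeys the bounds (a) or (b) with some constants independent of $\eps$, and if $\bB$ stays within $O(\delta)$ of $\cB$. We associate with it the potential
$$A^\bF_j(t,x)=A_{0,j}(x)-\int_0^t\!\int_0^1\bE_j\big(\eps t',\eps(x+ue_j)\big)\,du\,dt' .$$
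By Stokes' formula, its fields $E$ and $B$ are the averages of $\bE$ over the links and of $\bB$ over the plaquettes. Along this path, $\|\partial_t^kH\|\le C\delta^k$ and $\|\partial_t^kP_n\|\le C\delta^{n+k}$ for all $k$. By~\eqref{eq:adiab}, $\gamma-\gamma^N$ is negligible for $t\le C/(\eps\rho)$. In particular $\gamma=P_A+O(\delta)$.

\begin{prop}[Approximate solution]\label{prop:app}
For every $q>0$ there is an admissible field $\bF^\sharp$ such that $\bF^\sharp-\bF=O(\eps/\delta)$ in every $C^k$ and
$$\|\cE[A^{\bF^\sharp}]-j_{\rm ext}\|\le C\eps^q\qquad\text{for }0\le t\le s_*/(\eps\rho).$$
\end{prop}

\begin{proof}
For an admissible field, Lemma~\ref{lem:action} shows that $\cE[A^\bF]$ is equal, up to a negligible term, to
$$-\partial_t\frac{\delta\cS^N}{\delta E}-\curl^*\frac{\delta\cS^N}{\delta B}.$$
The two variational derivatives are quasi-local. On constant fields they are $\partial_E\cL^N$ and $\partial_B\cL^N$, where $\cL^N$ is the Taylor polynomial of $\cL$ of degree $N$ in $E$.

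Evaluate this expression on the lattice $X+\eps\Z^3$, for any $X\in\mathbb T^3$, and use Taylor's formula in $\eps$. The powers of the distance which appear are absorbed by the exponential decay. We obtain $\eps\,(\mathfrak e(\bF)+\eps\,\mathfrak r(\bF))(\eps t,X)$, with
$$\mathfrak e(\bF)=-\partial_s\,\partial_E\cL^N(\bF)-\curl\partial_B\cL^N(\bF).$$
The remainder $\mathfrak r$ is local in time and vanishes on constant fields. It is Lipschitz from bounded sets of $C^{k+N+2}$ to $C^k$, uniformly in $\eps$. It remains to solve $\mathfrak e+\eps\mathfrak r=\bJ$ approximately.

We first consider the linear problem
$$\mathfrak e'(\bF)(\se,\sfb)=-r,\qquad\partial_s\sfb+\curl\se=0,$$
where $r$, $\se$ and $\sfb$ vanish for $s\le0$. We claim that for every $k$ there is $k'$ such that
\begin{equation}\label{eq:macro}
\|(\se,\sfb)\|_{C^k}\le C\rho^{-1}\|r\|_{C^{k'}} .
\end{equation}
Put $\mathsf h=-\cL^N_{BE}\se-\cL^N_{BB}\sfb$ and $w=(\se,\mathsf h)$. The system becomes
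$$\partial_s(\mathsf Nw)=(\curl\mathsf h+r,\,-\curl\se),$$
where $\mathsf N$ is symmetric and $w\cdot\mathsf Nw=\se\cdot\cL^N_{EE}\se-\sfb\cdot\cL^N_{BB}\sfb$. This matrix is uniformly positive by Lemma~\ref{lem:garding}. Its derivatives are bounded, and those containing a $\partial_s$ are $O(\rho)$. In case (a) this follows from $\partial_s\bF=O(\delta)$, and in case (b) from the evenness of $\cL^N$.

The $L^2$ energy estimates for $w,\partial_sw,\dots,\partial_s^kw$ therefore have the growth rate $O(\rho)$. They give $\|\partial_s^kw\|_{L^2}\le C\rho^{-1}\|r\|_{C^k}$. As in~\cite{Sc}, we recover the space derivatives by ellipticity. The equation expresses the curls of both components of $w$ in terms of $\partial_s(\mathsf Nw)$ and $r$, and it gives $\dv(\mathsf Nw)=(\int_0^s\dv r,0)$. Since $\mathsf N>0$, we have
$$\|w\|_{H^{i+1}}\le C\big(\|\curl w\|_{H^i}+\|\dv\mathsf Nw\|_{H^i}+\|w\|_{H^i}\big).$$
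We apply this to each $\partial_s^kw$, and~\eqref{eq:macro} follows by induction on $i$ and $k$.

Now let $\bF_0=\bF$ and $r_n=\mathfrak e(\bF_n)+\eps\mathfrak r(\bF_n)-\bJ$. Define $\bF_{n+1}=\bF_n+f_n$, where $f_n$ solves the linear problem with $r=r_n$. We claim that, in every $C^k$,
$$r_n=O\Big(\frac{\eps\rho}\delta\Big(\frac\eps{\delta^2}\Big)^n\Big),\qquad f_n=O\Big(\frac\eps\delta\Big(\frac\eps{\delta^2}\Big)^n\Big).$$
For $N$ large, the bound on $r_0$ holds because $\mathfrak e(\bF)-\bJ=O(\delta^N)$ and $\mathfrak r(\bF)=O(\rho/\delta)$. The bound on $r_n$ implies that on $f_n$ by~\eqref{eq:macro}. The third derivatives of $\cL^N$ along admissible fields are $O(\rho/\delta)$, and $\bF_{n+1}-\bF=O(\eps/\delta)$. Hence $r_{n+1}$ is bounded by $C(\rho\eps/\delta^2+\eps)\le2C\rho\eps/\delta^2$ times a norm of $f_n$, which proves the claim.

Since $\eps/\delta^2=\eps^{1-2\theta}$, we can take $\bF^\sharp=\bF_n$, with $N$ and $n$ large.
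\end{proof}

\subsubsection*{Step 5: Linear stability}
The following estimate is the core of the proof. It is proved in Section~\ref{sec:linear}.

\begin{prop}[Bound on the linearized equation]\label{prop:linear}
There is a universal $p$ with the following property. Let $\bF^\sharp$ be admissible, let $\eps$ be small, and let $\cE'$ be the linearization of $\cE$ at $A^{\bF^\sharp}$. If $a(0)=\dot a(0)=0$ and $t\le s_*/(\eps\rho)$, then
$$\sup_{[0,t]}\big(\|a\|+\|\dot a\|\big)\le\eps^{-p}\sup_{[0,t]}\|\cE'a\| .$$
\end{prop}

\subsubsection*{Step 6: Conclusion}
Let $A^\sharp=A^{\bF^\sharp}$ be given by Proposition~\ref{prop:app}, and write $A=A^\sharp+a$ for the exact solution. Set $n(t)=\sup_{[0,t]}(\|a\|+\|\dot a\|)$. By Duhamel's formula and unitarity, the second derivative of $\gamma(t)$ with respect to the path $A$ is $O((1+t)^2)$. Since $t\le s_*\eps^{-2}$ and there are $3\eps^{-3}$ links, we have, after increasing $p$,
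$$\|\cE[A]-\cE[A^\sharp]-\cE'a\|\le\eps^{-p}n(t)^2 .$$
Proposition~\ref{prop:linear} then yields $n\le C\eps^{q-p}+\eps^{-2p}n^2$. We choose $q=3p+3$. As $n(0)=0$, a continuity argument gives $n\le2C\eps^{q-p}$ on the whole interval.

The fields of $A^\sharp$ differ from $\bF(\eps t,\eps x)$ by $O(\eps/\delta)$, which proves the first estimate in~\eqref{eq:main}. The density matrices of $A$ and $A^\sharp$ differ by $O(tn)=O(\eps)$, which proves the second.\qed

\section{Bound on the linearized equation: proof of Proposition~\ref{prop:linear}}\label{sec:linear}

We extend $\bE^\sharp$ smoothly~\cite{Se}, with the same bounds, so that it vanishes for $s\ge s_*/\rho+1$. We extend $\bB^\sharp$ by Faraday's law. The field remains admissible, the background $A(t)$ is defined on $\R$, and $\gamma-\gamma^N$ is negligible uniformly in $t$. We set
$$\lambda=M\eps\rho,\qquad\nu=\delta^{1/6},$$
where $M$ is a large constant to be chosen. The constants below do not depend on $M$, provided that $\eps$ is so small that $\lambda\le\delta$.

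We work in the complex spaces $L^2(\R,\ell^2)$ and $L^2(\R,\mathfrak S_2)$. Let $D=i\partial_t$ and $\partial_\lambda=\partial_t+\lambda$. The word \emph{frequency} refers to the spectrum of $D$, and $\Pi_I=\mathbf 1_I(D)$. We write $X\simeq X'$ when $\|X-X'\|$ is negligible.

Let $SX=[X,\gamma(t)]$. This self-adjoint operator commutes with $D-\sH$, and it satisfies $S^3=S$ and $S=S_0+O(\delta)$. The variation $Q$ of $\gamma$ solves $i\dot Q=\sH Q+SVa$. Therefore $\cM=e^{-\lambda t}\cE'e^{\lambda t}$ is given by
\begin{equation}\label{eq:M}
\cM=\kappa_E\partial_\lambda^2+U+V^*G_\lambda V,\qquad G_\lambda=(D-\sH+i\lambda)^{-1}S,
\end{equation}
with $U=\kappa_B\curl^*\curl+\diag(\tr\,\partial_l^2H\,\gamma)$. The operator $G_\lambda$ is causal, $\|G_\lambda\|\le1/\lambda$, and $G_\lambda^*=G_{-\lambda}$.

Let $\cK$ be minus the Hessian of $\cS^N$, with $(E,B)$ as independent variables. It is a symmetric differential operator in time, $\cK=\sum_kK_k(t)\partial_t^k$. By Lemma~\ref{lem:action}, its coefficients are bounded, and
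\begin{equation}\label{eq:K}
\|\partial_t^iK_k\|\le C\eps\rho\quad(i\ge1),\qquad
K_0=\begin{pmatrix}-\kappa_E-\chi&\xi\\\xi^*&K_B\end{pmatrix}+O(\delta)
\end{equation}
for some bounded $\xi$. Indeed, the coefficients depend on time only through $Y$, whose time derivatives are $O(\eps\delta)$. In case (b) they are also even functions of $Y=O(\delta)$. This is where we use gauge invariance.

We put $\cK_\lambda=\sum_kK_k\partial_\lambda^k$, $\sd a=(-\partial_\lambda a,\curl a)$ and $\sd^\dagger(v_1,v_2)=\partial_\lambda v_1+\curl^*v_2$. With $\Sigma=\diag(-1,1)$, an integration by parts gives
\begin{equation}\label{eq:ibp}
\langle\partial_\lambda a,\sd^\dagger v\rangle=\langle(\partial_t+\lambda\Sigma)\sd a,v\rangle .
\end{equation}

\subsubsection*{Frequency localization}
We use two standard facts about a bounded operator-valued function $X(t)$. First, for a smooth multiplier $\phi$,
\begin{equation}\label{eq:comm}
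\|[\phi(D),X]\|\le C\|\widehat{\phi'}\|_{L^1}\sup_t\|\dot X\| .
\end{equation}
Second, if $\|\partial_t^kX\|\le C_k\delta^k$ for all $k$, then
\begin{equation}\label{eq:sep}
\Pi_IX\Pi_{I'}\simeq0\qquad\text{when }\operatorname{dist}(I,I')\ge c\nu .
\end{equation}
Indeed, $X$ differs by $O((\delta/\nu)^k)$, for every $k$, from a function with frequencies in $(-c\nu,c\nu)$. Property~\eqref{eq:sep} applies to $\sH$ and $V$. It also applies to $S$ and $U$, since $\gamma\simeq\gamma^N$.

\begin{lemma}\label{lem:loc}
Let $I_0=[-6\nu,6\nu]$.

\emph{(i)} We have $\cM\Pi_{I_0}\simeq\sd^\dagger\cK_\lambda\sd\,\Pi_{I_0}$.

\emph{(ii)} If $I$ and $I'$ are half-lines separated by an interval of length at least $c\nu$ contained in $[-5\nu,5\nu]$, then $\Pi_IG_\lambda V\Pi_{I'}\simeq0$ and $\Pi_I\cM\Pi_{I'}\simeq0$.
\end{lemma}

\begin{proof}
Let $G^N_\lambda X=e^{-\lambda t}(\gamma^N)'[e^{\lambda t}X]$. This is a differential operator whose coefficients satisfy~\eqref{eq:sep}. Differentiating~\eqref{eq:gN} with respect to $H$, we get
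$$(D-\sH+i\lambda)G_\lambda^NX=[X,\gamma^N]+i\partial_\lambda\big(e^{-\lambda t}P_N'[e^{\lambda t}X]\big).$$
The last term has norm at most $C\sum_{k\le N+1}\delta^{N+1-k}\|\partial_\lambda^kX\|$. The same holds with $-\lambda$ in place of $\lambda$. Since $\lambda\ge\eps^2$, we deduce that
$$G_{\pm\lambda}\Pi_{I_0}\simeq G^N_{\pm\lambda}\Pi_{I_0},\qquad G_\lambda V\Pi_{I_0}\simeq G_\lambda^NV\Pi_{I_0}.$$
By the second relation, $\cM$ agrees at these frequencies with the linearized equation in which $j$ is replaced by $\sum_{n\le N}j_n$. Lemma~\ref{lem:action} then gives (i).

The first relation, its adjoint and~\eqref{eq:sep} show that $\Pi_JG_\lambda\Pi_{J'}\simeq0$ if $\operatorname{dist}(J,J')\ge c\nu$ and one of the two sets lies in $I_0$. For two half-lines we write
$$(D-\sH+i\lambda)\Pi_IG_\lambda\Pi_{I'}=\Pi_IS\Pi_{I'}+[\Pi_I,\sH]G_\lambda\Pi_{I'} .$$
The first term on the right is negligible. By~\eqref{eq:sep}, $[\Pi_I,\sH]\simeq[\Pi_I,\sH]\Pi_J$, where $J$ is an interval of length $c\nu/2$ centered at the endpoint of $I$. The second term is then negligible by the previous case. Thus $\Pi_IG_\lambda\Pi_{I'}\simeq0$. We insert $V$ and $V^*$ by means of~\eqref{eq:sep}, with slightly larger half-lines.
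\end{proof}

\subsubsection*{Low frequencies}
Assume that $a$ has its frequencies in $[-3\nu,3\nu]$, and let $f=\sd a=(\se,\sfb)$. We have $\|a\|\le\lambda^{-1}\|\se\|$, so negligible errors are harmless. By Lemma~\ref{lem:loc} and~\eqref{eq:ibp}, it suffices to estimate $\Re\langle\partial_tf+\lambda\Sigma f,\cK_\lambda f\rangle$.

By the symmetry of $\cK$ and~\eqref{eq:K},
$$\Re\langle\partial_tf,\cK f\rangle=-\tfrac12\langle f,[\partial_t,\cK]f\rangle=O(\eps\rho)\|f\|^2 .$$
Replacing $\cK$ by $\cK_\lambda$ in this term costs $O(\lambda\nu)\|f\|^2$. Next, $\cK_\lambda f=K_0f+O(\nu)\|f\|$, and the off-diagonal blocks in~\eqref{eq:K} cancel in $\Re\langle\Sigma f,K_0f\rangle$. Hence
$$\Re\langle\Sigma f,\cK_\lambda f\rangle=\langle\se,(\kappa_E+\chi)\se\rangle+\langle\sfb,K_B\sfb\rangle+O(\nu)\|f\|^2 .$$
Since $\chi\ge0$ and $\dv\sfb=0$, Lemma~\ref{lem:garding} gives
\begin{equation}\label{eq:low}
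\Re\langle\partial_\lambda a,\cM a\rangle\ge(c\lambda-C\eps\rho)\|\sd a\|^2 .
\end{equation}

\subsubsection*{High frequencies}
Assume now that $a\in H^2(\R,\ell^2)$ has its frequencies in $[2\nu,\infty)$. We claim that
\begin{equation}\label{eq:high}
\Re\big\langle|D|^{-1}\partial_\lambda a,\cM a\big\rangle\ge c\lambda\,\big\||D|^{-1/2}\sd a\big\|^2 .
\end{equation}
As $\cM$ is real, the same then holds for frequencies in $(-\infty,-2\nu]$.

Let $Q=G_\lambda Va$. Then $S^2Q=Q$ and
\begin{equation}\label{eq:Q}
DQ=\sH Q+SVa-i\lambda Q .
\end{equation}
The operator $S(D-\sH)$ is symmetric, so we have the exact identity
$$\Im\langle Va,Q\rangle=\Im\langle(D-\sH+i\lambda)Q,SQ\rangle=-\lambda\langle Q,SQ\rangle .$$
This is the conservation of the wave action. Using $D^{-1}\partial_\lambda=-i+\lambda D^{-1}$ and~\eqref{eq:M}, we find that the left side of~\eqref{eq:high} equals
$$\lambda\big(\kappa_E\|D^{-1/2}\partial_\lambda a\|^2+\mathcal I\big),\qquad
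\mathcal I=\langle Q,SQ\rangle+\Re\langle D^{-1}a,Ua+V^*Q\rangle .$$
The first term of $\mathcal I$ has no sign. We use~\eqref{eq:Q} to complete it to an energy.

Let $r=\nu^{-1/2}r_1(D/\nu)$, where $r_1$ is smooth, vanishes on $(-\infty,1/2]$ and equals $\omega^{-1/2}$ for $\omega\ge1$. Then $\|r\|\le C\nu^{-1/2}$. By~\eqref{eq:comm}, the commutators of $r$ with $\sH$, $V$, $S_0$ and $\diag(\tr\,\partial_l^2H\,P_A)$ are $O(\delta\nu^{-3/2})$. Set
$$a'=ra,\qquad Q'=rQ,\qquad Q''=S_0^2Q' .$$
From $S^2Q=Q$ we get $\|Q'-Q''\|\le C\delta\nu^{-3/2}\|Q\|$. By Lemma~\ref{lem:loc}(ii), $Q-r^2DQ$ is negligible relative to $\|a\|$.

We substitute $r^2DQ$ for the first $Q$ in $\langle Q,SQ\rangle$ and use~\eqref{eq:Q}. We then replace $\gamma$ by $P_A$ and move one factor $r$ to each side. Up to errors $O(\delta\nu^{-2})(\|a\|^2+\|Q\|^2)$, this gives
\begin{align*}
\langle Q,SQ\rangle&\approx\langle Q'',|\sH|Q''\rangle+\Re\langle Va',Q''\rangle,\\
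\Re\langle D^{-1}a,V^*Q\rangle&\approx\Re\langle Va',Q''\rangle,\\
\Re\langle D^{-1}a,Ua\rangle&\approx\kappa_B\|\curl a'\|^2+\big\langle a',\diag(\tr\,\partial_l^2H\,P_A)a'\big\rangle .
\end{align*}
We complete the square with $Z=|\sH|^{1/2}Q''+|\sH|^{-1/2}S_0^2Va'$. By~\eqref{eq:Fpp}, what remains is the Hessian of the static energy. Thus~\eqref{eq:KB} and Lemma~\ref{lem:garding} yield
\begin{equation}\label{eq:I}
\mathcal I\ge\|Z\|^2+c\|\curl a'\|^2-C\delta\nu^{-2}\big(\|a\|^2+\|Q\|^2\big).
\end{equation}

It remains to absorb the error. Up to a negligible term, \eqref{eq:Q} gives
$$\|Q\|^2=\langle rDQ,Q'\rangle\le C\nu^{-1/2}(\|Q\|+\|a\|)\|Q'\| .$$
On the other hand, $\|Q'\|\le C(\|Z\|+\nu^{-1/2}\|a\|+\delta\nu^{-3/2}\|Q\|)$. Since $\delta\nu^{-2}\to0$, we obtain
$$\|Q\|\le C\big(\nu^{-1/2}\|Z\|+\nu^{-1}\|a\|\big).$$
Finally, $\|a\|^2\le\nu^{-1}\|D^{-1/2}\partial_\lambda a\|^2$. The error in~\eqref{eq:I} is therefore at most
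$$C\delta\nu^{-5}\big(\|Z\|^2+\|D^{-1/2}\partial_\lambda a\|^2\big).$$
As $\delta\nu^{-5}=\nu\to0$, this proves~\eqref{eq:high}.

\subsubsection*{Gluing the two estimates}
Choose real smooth multipliers $\phi_0,\phi_\pm$, which are fixed functions of $D/\nu$, such that $\phi_0^2+\phi_+^2+\phi_-^2=1$. We require $\phi_0$ to be supported in the frequencies $[-3\nu,3\nu]$, and $\phi_\pm$ in $\pm[2\nu,\infty)$. Let $g_0=1$, $g_\pm=\nu|D|^{-1}$ and $g=\sum_\sigma g_\sigma\phi_\sigma^2\le1$. For $a\in H^2(\R,\ell^2)$ and $a_\sigma=\phi_\sigma a$,
$$\langle g\partial_\lambda a,\cM a\rangle=\sum_\sigma\big\langle g_\sigma\partial_\lambda a_\sigma,\,\cM a_\sigma+[\phi_\sigma,\cM]a\big\rangle .$$

Each $\phi_\sigma$ is constant on both components of $\{|\omega|>3\nu\}$. With $\Pi=\Pi_{[-4\nu,4\nu]}$, Lemma~\ref{lem:loc} thus gives
$$[\phi_\sigma,\cM]\simeq\Pi[\phi_\sigma,\cM]\Pi\simeq\Pi\,\sd^\dagger[\phi_\sigma,\cK_\lambda]\,\sd\,\Pi .$$
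By~\eqref{eq:comm} and~\eqref{eq:K}, $\|[\phi_\sigma,\cK_\lambda]\Pi\|\le C\eps\rho/\nu$. The factor $1/\nu$ is compensated by $\|(\partial_t+\lambda\Sigma)\Pi\|\le5\nu$ in~\eqref{eq:ibp}. The commutator terms are hence bounded by $C\eps\rho\|g^{1/2}\sd a\|^2$. Here we absorbed the negligible errors by means of $\|a\|\le C\lambda^{-1}\|g^{1/2}\partial_\lambda a\|$, fixing $N$ large enough.

Adding~\eqref{eq:low} and~\eqref{eq:high}, and then choosing $M$ large, we arrive at
\begin{equation}\label{eq:coercive}
\Re\langle g\partial_\lambda a,\cM a\rangle\ge c\lambda\|g^{1/2}\partial_\lambda a\|^2 .
\end{equation}

The operator $\kappa_E\partial_\lambda^2$ also satisfies~\eqref{eq:coercive}. So do all the operators
$$\cM_u=\kappa_E\partial_\lambda^2+u(U+V^*G_\lambda V),\qquad0\le u\le1,$$
and therefore $\|a\|\le C\lambda^{-2}\|\cM_ua\|$. Now $\cM_0$ has a causal inverse, and $\cM_1-\cM_0$ is bounded and causal. Increasing $u$ in finitely many steps with Neumann series, we conclude that $\cM$ has a causal inverse, of norm at most $C\lambda^{-2}$.

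Let finally $a$ be as in the proposition, and extend $\cE'a$ by zero outside $[0,t]$. By causality, uniqueness for the linear equation and $\lambda t\le Ms_*$, we get
$$\|a\|_{L^2(0,t)}\le C\lambda^{-2}\|\cE'a\|_{L^2(0,t)}.$$
The equation then bounds $\ddot a$ with a further factor $\lambda^{-1}$. We integrate in time, and the proposition follows since $t$ and $\lambda^{-1}$ are $O(\eps^{-2})$.\qed

\section{The continuum limit: proof of Theorem~\ref{thm:cont}}

\subsubsection*{Covariant operators}
For constant $B$ and $v\in\Z^3$, let $T_v\psi(x)=e^{-\frac i2B\cdot(x\times v)}\psi(x+v)$. Then $T_vT_w=e^{-\frac i2B\cdot(v\times w)}T_{v+w}$. We consider operators $X=\sum_vX_vT_v$ with rapidly decaying matrix coefficients. They carry the trace $\tau(X)=\tr_{\C^4}X_0$, the norms $\|X\|_p=\tau(|X|^p)^{1/p}$, which satisfy H\"older's inequality, and the derivations $\nabla_jX=i[X,x_j]$.

We let $\partial_B$ act on the coefficients $X_v$, as in Bellissard's calculus (see~\cite{ST}). The multiplication rule gives
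$$\partial_{B_k}(XY)=(\partial_{B_k}X)Y+X\partial_{B_k}Y+\frac i2\sum_{i,j}\epsilon_{kij}\nabla_iX\,\nabla_jY .$$
Since $\partial_BH=0$, we have
\begin{equation}\label{eq:rules}
\partial_mR=R\beta R,\quad\nabla R=R(\nabla H)R,\quad\partial_{B_k}R=\frac i2\sum_{i,j}\epsilon_{kij}R(\nabla_iH)R(\nabla_jH)R .
\end{equation}

Assume that $|B|\le Km^2$ and $m\le1$. Write $T_j=c_j+is_j$ with $c_j,s_j$ self-adjoint. The commutators of different $T_j$ are $O(|B|)$, so that
$$H^2=\sum_js_j^2+(m+W)^2+O(|B|).$$
We have $s_j^2+(1-c_j)^2=2(1-c_j)$. The cross terms in $W^2$ are non-negative up to $O(|B|)$, because $2(1-c_j)=(T_j-1)^*(T_j-1)$. Hence $H^2\ge2W-C|B|$. Together with $H^2\ge m^2$, this gives
\begin{equation}\label{eq:H2}
H^2\ge c_K(W+m^2).
\end{equation}
From now on $R=(i\omega-H)^{-1}$ with $\omega\in\R$. By~\eqref{eq:H2} and the diamagnetic inequality for $e^{-uW}$,
\begin{equation}\label{eq:Rp}
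\|R\|_p^p\le C\int_{[-\pi,\pi]^3}\frac{dk}{(|k|^2+\omega^2+m^2)^{p/2}} .
\end{equation}
Thus $I_p=\int\|R\|_p^p\,d\omega$ is $O(1)$ for $p=2,3$, is $O(\log(2/m))$ for $p=4$, and is $O(m^{4-p})$ for $p\ge5$.

\subsubsection*{Stability}
For a plane wave $a_j(x)=\hat a_je^{ik\cdot x}$ we have $Va=e^{ik\cdot x}\sum_j\hat a_jV_j(k)$, where the $V_j(k)$ are covariant, bounded and smooth in $k$. We deform $\Gamma$ to the imaginary axis. The symbol of $\cF''$ is then a constant matrix plus
$$\int\tau\big(V_i(k)^*\,e^{-ik\cdot x}Re^{ik\cdot x}\,V_j(k)\,R\big)\frac{d\omega}{2\pi}.$$
By~\eqref{eq:rules}, its second derivatives in $k$ are bounded by $C(I_2+I_3+I_4)\le C_K\log(2/m)$. By~\eqref{eq:KB}, the symbol vanishes to second order at $k=0$, and it vanishes on the kernel of $\widehat\curl(k)$. On the orthogonal complement of this kernel, $|\widehat\curl(k)\hat a|\ge c|k||\hat a|$. Therefore
$$|\langle a,\cF''a\rangle|\le C_K\log(2/m)\|\curl a\|^2,$$
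which proves the first part of (i).

\subsubsection*{Power counting}
For constant fields, $\partial_t=E\cdot\nabla$ in~\eqref{eq:Pn}. After four further derivatives in the mass, the contour can be deformed, and we get
\begin{equation}\label{eq:d5}
\partial_m^5\cL_n=-\int\partial_m^4\,\tau\big(\beta(-iR\,E\cdot\nabla)^nR\big)\frac{d\omega}{2\pi}.
\end{equation}
Let $d=n+|\alpha|$. By~\eqref{eq:rules}, $\partial_m^5\partial_B^\alpha\cL_n$ is a finite sum of terms
$$\int\tau(X_1R\cdots X_pR)\,d\omega,\qquad5\le p\le5+2d,$$
multiplied by monomials of degree $n$ in $E$. Each $X_i$ is $1$, $\beta$, or some $\nabla^rH$ with $r\ge1$. The value $p=5+2d$ occurs only when no $\nabla^rH$ with $r\ge2$ is present. Each term is $O(m^{4-p})$.

We rescale by setting $\cL_n^h(\mu)=h^{-4}\cL_n(h^2E,h^2B)|_{m=h\mu}$. Locally uniformly in $(E,B)$, we then have
\begin{equation}\label{eq:dom}
|\partial_\mu^5\partial_B^\alpha\cL_n^h(\mu)|\le C\mu^{-1-2d},\qquad1\le\mu\le1/h .
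\end{equation}
At fixed $\mu$, the terms with $p<5+2d$ contribute $O(h)$. All derivatives of $\cL_n$ are bounded at $m=1$. Taylor's formula at $\mu=1/h$ thus gives, for $d\ge2$,
\begin{equation}\label{eq:taylor}
\partial_B^\alpha\cL_n^h(1)=-\int_1^{1/h}\frac{(\mu-1)^4}{4!}\,\partial_\mu^5\partial_B^\alpha\cL_n^h(\mu)\,d\mu+O(h^{2d-4}).
\end{equation}
For $d=2$ this is $O(\log(2/h))$, which completes the proof of (i).

\subsubsection*{Convergence of the traces}
We fix $\mu$ and show that $\partial_\mu^5\cL_n^h$ converges to the right side of~\eqref{eq:d5} computed in the continuum. There $H=\alpha\cdot\pi+\mu\beta$ with $\pi=-i\nabla-B\times x/2$, and $\tau$ is the trace per unit volume.

We view the rescaled operators on $h\Z^3$, with Dirac operator $h^{-1}H$ and trace $\tau_h=h^{-3}\tau$. By~\eqref{eq:Rp} and dominated convergence, it suffices to consider $\tau_h(X)$ at fixed $\omega$. Here $X=X_1R\cdots X_pR$ with $p\ge5$, and each $X_i$ is $1$, $\beta$ or $\alpha_jc_j+\beta s_j$.

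Let $\varphi\ge0$ be smooth, of integral one and supported in a ball of radius $\eta\le1$ about the origin. Set $\Xi=h^3\sum_{v\in h\Z^3}\varphi(-v)T_v$. Up to a phase $O(|v|^2)$, $T_v$ is a product of $O(|v|/h)$ elementary translations. Hence~\eqref{eq:H2} gives $\|R(1-T_v)\|\le C|v|$ for $|v|\le2$, and therefore
$$\limsup_{h\to0}\|R(1-\Xi\,\Xi^*)\|\le C\eta .$$
The other $p-1\ge4$ resolvents are controlled by~\eqref{eq:Rp}. Up to $O(\eta)+o(1)$, we may thus replace $\tau_h(X)$ by
$$\tau_h(\Xi^*X\Xi)=\sum_{i=1}^4\langle\varphi u_i,X\varphi u_i\rangle_{\ell^2(h\Z^3)},$$
where $(u_i)$ is an orthonormal basis of $\C^4$ and the measure on $h\Z^3$ is $h^3$ times the counting measure. The same estimate holds in the continuum.

On Schwartz functions $T_j=e^{ih\pi_j}$. So the lattice Dirac operator and the $X_i$, applied to the restriction of such a function, differ from the restrictions of their continuum versions by $o(1)$ in $\ell^2(h\Z^3)$. The continuum resolvent preserves the Schwartz class, since it commutes with magnetic translations and has a rapidly decaying integrable kernel. By the resolvent identity, the same approximation holds for $R$. The last display therefore converges to its continuum version, and we conclude by letting $\eta\to0$.

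\subsubsection*{Computation in the continuum}
For $\tilde E\in\R^3$, let $H(x_4)=\alpha\cdot(\pi+x_4\tilde E)+\mu\beta$, and let $\mathcal G=(\partial_4-H(x_4))^{-1}$ on $L^2(\R^4,\C^4)$. Then
$$-\mathcal G\beta=(\mu+\slashed D)^{-1}=\int_0^\infty(\mu-\slashed D)\,e^{u\slashed D^2}e^{-u\mu^2}\,du,$$
where $\slashed D$ is the skew-adjoint Euclidean Dirac operator in the constant field $(\tilde E,B)$.

By Mehler's formula (see~\cite{Sw}), the kernel of $e^{u\slashed D^2}$ is a phase times a Gaussian. Its matrix trace on the diagonal is $\Phi(u)/(4\pi^2u^2)$, where $\Phi$ is taken at $E=-i\tilde E$. The Gaussian and its derivatives with respect to the fields are $O((1+u)^Cu^{-2}e^{-|x|^2/8u})$, and applying $\slashed D$ costs a factor $u^{-1/2}$ in this bound, with a different constant in the exponent. So the kernel of $\mathcal G$ is a phase times a function which depends smoothly on the fields in polynomially weighted $L^1$ spaces. The kernel of $\partial_\mu^4\mathcal G$ and its derivatives with respect to the fields are moreover continuous, because $\partial_\mu^4e^{-u\mu^2}$ and $\partial_\mu^4(\mu e^{-u\mu^2})$ are $O(u^2)$.

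The operator
$$\mathsf g(x_4)=\int\mathcal G(x_4,y_4)\,e^{-i\omega(x_4-y_4)}\,dy_4$$
solves $(i\omega+\partial_4-H(x_4))\mathsf g=1$. Magnetic translations in $x_4$ give $\partial_4\mathsf g=\tilde E\cdot\nabla\mathsf g$. At $x_4=0$ we thus have $\mathsf g=R-R\,\tilde E\cdot\nabla\mathsf g$, and the term of degree $n$ in the Taylor expansion of $\mathsf g$ is $(-R\,\tilde E\cdot\nabla)^nR$.

By Fourier inversion in $\omega$, the continuum value of~\eqref{eq:d5} is therefore the term of degree $n$, evaluated at $\tilde E=iE$, of
$$\tr_{\C^4}\big[\partial_\mu^4(\mu+\slashed D)^{-1}\big](0,0)=-\frac1{8\pi^2}\int_0^\infty\partial_\mu^5\big(e^{-u\mu^2}\big)\Phi(u)\frac{du}{u^3}.$$
The term containing $\slashed D$ has dropped out, since it is a product of an odd number of Dirac matrices.

The bounds~\eqref{eq:dom} hold for every $\alpha$, so this pointwise convergence extends, locally uniformly, to all derivatives in $B$. For $d\ge3$, the terms subtracted in~\eqref{eq:LEH} do not contribute, and the limit of $\partial_\mu^5\partial_B^\alpha\cL_n^h$ is $\partial_\mu^5\partial_B^\alpha\cL_n^{\rm EH}$, with mass $\mu$. We pass to the limit in~\eqref{eq:taylor} by dominated convergence. Since $\partial_\mu^k\partial_B^\alpha\cL_n^{\rm EH}=O(\mu^{4-2d-k})$ as $\mu\to\infty$, the limit is $\partial_B^\alpha\cL_n^{\rm EH}|_{m=1}$.

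Finally, the Taylor polynomials of order two of $\cL_n^{\rm ren}$ and $\cL_n^{\rm EH}$ vanish at the origin. The convergence of the remaining derivatives follows by integration, and this proves (ii).\qed

\end{document}
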